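# Input correlation in one-way communication: sharp and quantum forms of the Jain–Zhang bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jain and Zhang bounded classical one-way distributional complexity by $O((I+1)\,\mathrm{VC}(f))$, where $I$ is the mutual information between the inputs. They also proved a quantum lower bound for product distributions. We strengthen both theorems. For every partial function, output alphabet and input distribution, a $q$-qubit entanglement-assisted message can be replaced by $O((I+1)q)$ classical bits, with an arbitrarily small constant increase in error. We determine the optimal form of the VC bound, which is $\Theta(\mathrm{VC}\cdot(I/\varepsilon+\log(1/\varepsilon)))$. Finally, we show that without a bound on the correlation the quantum advantage can be exponential even for total Boolean functions, when both models have shared randomness.

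## 1. Previous and new results

All protocols are one-way, from Alice to Bob, and their cost is the maximum message length. Input and output sets are finite, Hilbert spaces are finite-dimensional, and $\log=\log_2$.

Let $f:X\times Y\to Z\cup\{*\}$, where every answer is correct on $*$. For a distribution $\mu$ on $X\times Y$, let $I$ be the mutual information between the inputs, in bits.

- $D^\mu_\varepsilon(f)$ and $Q^{*,\mu}_\varepsilon(f)$ are the classical and the entanglement-assisted quantum complexity with average error $\varepsilon$ under $\mu$.
- $R(f)$, $Q^{\rm pub}(f)$ and $Q^*(f)$ are the public-coin classical, public-coin quantum (without entanglement) and entanglement-assisted complexities with worst-case error $1/3$.
- $\mathrm{rec}^\mu_\alpha(f)$ is the least value of $\log(1/\mu(S\times Y))$ over sets $S\subseteq X$ on which some function of $y$ has conditional error at most $\alpha$.

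### 1.1 What was known

**Dimension bounds.** For total Boolean $f$ of VC dimension $d$, Jain and Zhang [JZ] proved
$$D^\mu_\varepsilon(f)=O\!\left(\tfrac d\varepsilon\log\tfrac1\varepsilon\,\big(\tfrac I\varepsilon+1\big)\right).$$
They asked whether $O(I+d)$ holds at constant error. For $K$-valued functions their bound uses the pseudo-dimension and has a factor $K^4/\varepsilon^5$. Bottesch, Gavinsky and Klauck [BGK] improved the Boolean bound to $O(d(I+1)/\varepsilon)$, and to $O(d\log(1/\varepsilon))$ when $I=0$.

**Quantum lower bounds.** For product $\mu$, [JZ] showed that $\Omega(\mathrm{rec}^\mu_\alpha(f))$ qubits are needed at error $\alpha^3/8$, or at error $\alpha^6/(2\cdot15^4)$ for partial functions.

Boddu, Jain and Lin [BJL] proved $D^\mu_{2\varepsilon+\eta}\le 2Q^{*,\mu}_\varepsilon+O(\log\log(1/\eta))$ for product $\mu$ that avoid $*$. More precisely, their error is $2\varepsilon-\varepsilon^2|Z|/(|Z|-1)+\eta$. For non-product $\mu$ they treat Boolean functions without entanglement, and lose a factor equal to the column sparsity of $f$, which can be $|X|/2$.

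Aaronson [Aar] simulated worst-case unassisted protocols for Boolean functions with overhead $O(\log|Y|)$.

**Total functions.** The largest known gap between $R$ and $Q^{\rm pub}$ for a total function is quadratic, due to Gavinsky [Gav]. An exponential gap is known when the quantum protocol has prior entanglement [AKLN]. Without entanglement, an exponential gap is posed as an open problem in [ADGG].

### 1.2 What is new

The main result has the shape of the Jain–Zhang upper bound, with the VC dimension replaced by the quantum cost under the same distribution.

**Theorem 1.** For every $f:X\times Y\to Z\cup\{*\}$, every $\mu$, every $\varepsilon\ge0$ and every $0<\eta\le1$,
$$D^\mu_{\varepsilon+\eta}(f)\ \le\ 18\,\frac{\varepsilon+\eta}{\eta^2}\,(I+3)\,Q^{*,\mu}_\varepsilon(f)+\log\ln\frac3\eta+2 .$$

The bound does not depend on $|Z|$, and the error is not doubled. The second point is new even when $I=0$. (The bounds of [BJL] remain better when $I=0$ and doubling is acceptable, or when the columns are very sparse.)

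**Corollary.** For all constants $0\le\varepsilon<\alpha<1$, and all $f$ and $\mu$,
$$\mathrm{rec}^\mu_\alpha(f)=O\big((I+1)\,Q^{*,\mu}_\varepsilon(f)+1\big).$$
Also $R(f)=O((I+1)Q^*(f)+1)$, where $I\le\log|Y|$ is taken under a hard distribution for $f$.

The first statement extends the quantum theorem of [JZ] to all distributions and to prior entanglement. It replaces the error thresholds of order $\alpha^3$ and $\alpha^6$ by any $\varepsilon<\alpha$. The second statement contains Aaronson's theorem.

**Theorem 2.** Let $0<\varepsilon\le1/2$ and $d\ge1$.

(a) If $f$ is total and Boolean with VC dimension $d$, then
$$D^\mu_\varepsilon(f)\le d\left(\frac I\varepsilon+\log\frac1\varepsilon+8\right).$$

(b) Suppose that $f$ is total and $K$-valued with DS (Daniely–Shalev-Shwartz) dimension $d$, or that $K=2$, $f$ is partial with VC dimension $d$, and $\mu$ avoids $*$. Then $D^\mu_\varepsilon(f)=O(d(I+\log K)/\varepsilon)$.

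**Theorem 3.** There are constants $c,\varepsilon_0>0$ such that the following hold for $0<\varepsilon\le\varepsilon_0$.

(a) For all $d\ge1$ and $k\ge0$, there are a total Boolean $f$ of VC dimension $d$ and a $\mu$ with $I\le k$ such that $D^\mu_\varepsilon(f)\ge c\,d\,(k/\varepsilon+\log(1/\varepsilon))$.

(b) For all $k\ge1$ and $q\ge k/\varepsilon$, there are a total Boolean $f$ and a $\mu$ with $I\le k$ such that $Q^{*,\mu}_0(f)\le q$ and $D^\mu_\varepsilon(f)\ge c\,qk/\varepsilon$.

So Theorem 2(a) is optimal in all its parameters, and the $O(I+d)$ question of [JZ] has a negative answer. Theorem 1 is optimal in the range of part (b).

The last theorem shows that the correlation factor in the Corollary cannot be replaced by any subexponential function of the quantum cost, even for total functions and without entanglement.

**Theorem 4.** For every $t\ge2$ there is a total Boolean function $f$ with $Q^{\rm pub}(f)=O(\log t)$ and $R(f)\ge t$.

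This answers the question of [ADGG] in the public-coin model, which is the model used in [Gav] and [AKLN]. The proof gives no bound on the input length. It therefore gives no separation when the quantum players lack shared randomness.

## 2. Tools

Let $\nu$ be the marginal of $\mu$ on $Y$, and let $\mu_x$ be the law of $y$ given $x$. Put $k_x=\mathrm{KL}(\mu_x\|\nu)$, in bits, so that $\mathbb E_xk_x=I$.

We use two standard inequalities for distributions $P,P'$. If $P(E)=\alpha$, data processing gives
$$\mathrm{KL}(P\|P')\ge\alpha\log\frac1{P'(E)}-H_2(\alpha),\qquad H_2(\alpha)\le\min\{1,\ \alpha\log(e/\alpha)\}.\tag{1}$$
For any real function $g$, the Donsker–Varadhan inequality gives
$$\mathbb E_P\,g\le(\ln2)\,\mathrm{KL}(P\|P')+\ln\mathbb E_{P'}e^{g}.\tag{2}$$

A *hypothesis* is a possibly randomized map $Y\to Z$. Its *error on $x$* is its probability of answering incorrectly when $y\sim\mu_x$. The following is the usual rejection-sampling argument.

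**Lemma 5.** Suppose that one distribution over hypotheses gives, for every $x$, probability at least $2^{-b}$ to hypotheses whose error on $x$ is at most $\alpha_x$. Then for $0<\zeta\le1/3$,
$$D^\mu_{\mathbb E\alpha_x+\zeta}(f)\le b+\log\ln(1/\zeta)+1.$$

*Proof.* Publicly sample $2^C$ hypotheses, where $C=\lceil b+\log\ln(1/\zeta)\rceil$. Alice names one whose error on $x$ is at most $\alpha_x$, and Bob applies it. No such hypothesis is on the list with probability at most $\exp(-2^{C-b})\le\zeta$. Finally, fix all the coins. ∎

## 3. Proof of Theorem 1

The idea that Alice teaches Bob her quantum message is Aaronson's [Aar]. We use matrix multiplicative-weights updates, as in the online learning of quantum states [ACHKN]. The new step is to run these updates without any input from Alice, on examples that the learner labels itself. We then bound from below the probability that it ends at a good state.

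Fix a $q$-qubit protocol with error at most $\varepsilon$. Let $\rho_x$ be the joint state of the message $M$ and Bob's share $B$ of the entanglement. Let $\{E_{y,z}\}_z$ be Bob's measurement on input $y$.

The marginal $\tau$ of $\rho_x$ on $B$ does not depend on $x$. Restrict $B$ to the support of $\tau$, so that $\sigma=2^{-q}\,\mathbb 1\otimes\tau$ has full rank. For a full-rank state $\omega$, define
$$\Phi_x(\omega)=\operatorname{Tr}\rho_x(\ln\rho_x-\ln\omega)\ge0 .$$
With entropy in nats, the Araki–Lieb inequality gives
$$\Phi_x(\sigma)=q\ln2-S(M|B)_{\rho_x}\le2q\ln2.\tag{3}$$

Set
$$\theta=\frac{\eta}{3(\varepsilon+\eta)},\qquad\delta=\frac{\eta}{3(I+3)},\qquad\lambda=\frac\theta{1-\theta},\qquad\beta=\frac1{\theta\delta}.$$

**The random process.** Start at $\sigma$. At a state $\omega$, stop with probability $1/2$. Otherwise draw $y\sim\nu$, draw $z$ with probability $p=\operatorname{Tr}(\omega E_{y,z})$, and move to
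$$\omega'=\frac{\exp(\ln\omega+sE_{y,z})}{\operatorname{Tr}\exp(\ln\omega+sE_{y,z})},\qquad s=\ln(1+\lambda/p).$$
The final state $\omega$ defines the hypothesis that answers $z$ on $y$ with probability $\operatorname{Tr}(\omega E_{y,z})$. The process does not depend on $x$.

Now fix $x$ and write $\Phi=\Phi_x$. If $z=f(x,y)\ne*$, put
$$p=\operatorname{Tr}(\omega E_{y,z}),\qquad r=\operatorname{Tr}(\rho_xE_{y,z}),\qquad g_\omega(y)=(1-\theta)(1-p)-(1-r).$$
If $f(x,y)=*$, put $g_\omega(y)=0$. In both cases $g_\omega(y)$ is $1-\theta$ times the error of $\omega$ at $y$, minus the error of the quantum protocol at $(x,y)$.

**Lemma 6.** Suppose $g=g_\omega(y)\ge\delta$. Then $p>0$. If $\omega'$ results from the move $(y,f(x,y))$ and $\Delta=\Phi(\omega)-\Phi(\omega')$, then
$$\beta\Delta\ge1\qquad\text{and}\qquad p\,e^{\beta\Delta}\ge e^{g/\delta-1}.$$

*Proof.* Write $E=E_{y,f(x,y)}$ and $p'=\theta+(1-\theta)p$, so that $g=r-p'$. Since $g>0$, we have $p<1$ and $E\neq0$. Since $\omega$ has full rank, $p>0$.

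The Golden–Thompson inequality and the bound $e^{sE}\le\mathbb 1+(e^s-1)E$ give
$$\operatorname{Tr}\exp(\ln\omega+sE)\le\operatorname{Tr}(\omega e^{sE})\le1+\lambda.$$
Hence $\Delta\ge sr-\ln(1+\lambda)$. Direct substitution shows that
$$sp'-\ln(1+\lambda)=p'\ln\frac{p'}p+(1-p')\ln\frac{1-p'}{1-p}\ge0.$$
Therefore $\Delta\ge s(r-p')=sg$.

We need two bounds on $s$. First, $s\ge\ln(1+\lambda)\ge\theta$. Second, weighted AM–GM gives $e^s\ge1-\theta+\theta/p\ge p^{-\theta}$. So $s/\theta\ge\max\{1,\ln(1/p)\}$. It follows that $\beta\Delta\ge(s/\theta)(g/\delta)\ge1$, and that
$$\beta\Delta\ge\frac s\theta+\frac s\theta\Big(\frac g\delta-1\Big)\ge\ln\frac1p+\frac g\delta-1.\qquad∎$$

The progress of a move thus pays for the probability $p$ of guessing its label. This is why $|Z|$ does not appear in the theorem.

Call $\omega$ *good* if $\mathbb E_{y\sim\nu}\,e^{g_\omega(y)/\delta}\le3e$. Let $W(\omega)$ be the probability that the process started at $\omega$ stops at a good state.

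**Lemma 7.** $W(\omega)\ge\frac12e^{-\beta\Phi(\omega)}$ for every full-rank $\omega$.

*Proof.* We use strong induction on $\lfloor\beta\Phi(\omega)\rfloor$. If $\omega$ is good, then $W(\omega)\ge1/2$. Otherwise
$$\mathbb E_\nu\big[\mathbf 1_{g_\omega\ge\delta}\,e^{g_\omega/\delta-1}\big]>3-1=2 .$$
By Lemma 6, every move $(y,f(x,y))$ with $g_\omega(y)\ge\delta$ lowers $\beta\Phi$ by at least $1$. Since $\Phi\ge0$, this case cannot occur when $\beta\Phi(\omega)<1$. Applying the induction hypothesis after these moves, and then Lemma 6, gives
$$W(\omega)\ge\tfrac12\,\mathbb E_\nu\Big[\mathbf 1_{g_\omega\ge\delta}\;p\cdot\tfrac12e^{-\beta\Phi(\omega)+\beta\Delta}\Big]\ge\tfrac12e^{-\beta\Phi(\omega)}.\qquad∎$$

By (3), for every $x$ the process started at $\sigma$ stops at a good state with probability at least $2^{-2q\beta-1}$.

Let $\varepsilon_x$ be the error of the quantum protocol on $x$. If $\omega$ is good, then (2) and $\ln(3e)<3$ give $\mathbb E_{\mu_x}g_\omega\le\delta(k_x+3)$. So the error of $\omega$ on $x$ is at most
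$$\alpha_x=\frac{\varepsilon_x+\delta(k_x+3)}{1-\theta},\qquad\text{and}\qquad\mathbb E\alpha_x\le\frac{\varepsilon+\eta/3}{1-\theta}\le\varepsilon+\frac{2\eta}3 .$$
Lemma 5 with $b=2q\beta+1$ and $\zeta=\eta/3$ proves Theorem 1. ∎

**Proof of the Corollary.** Put $\eta=(\alpha-\varepsilon)/2$ and take the deterministic $C$-bit protocol from Theorem 1. Messages of probability less than $\eta2^{-C}$ have total probability at most $\eta$. If every other message had conditional error above $\alpha$, the total error would exceed $(1-\eta)\alpha\ge\varepsilon+\eta$. Hence $\mathrm{rec}^\mu_\alpha(f)\le C+\log(1/\eta)$.

For the second statement, reduce the quantum error to $1/4$ by repetition. Then apply Theorem 1 with $\eta=1/12$, and use Yao's principle. ∎

## 4. Proof of Theorem 2

**(a)** We follow the covering approach of [BGK], with a sharper change of measure. Haussler's theorem [Hau] gives a set of at most $e(d+1)(2e/\delta)^d$ rows of $f$ such that every row is within $\nu$-distance $\delta$ of one of them. Alice names the nearest one. Take $\delta=\varepsilon2^{-I/\varepsilon}/e$.

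Under the product of the marginals of $\mu$, the error is at most $\delta$. Let $\varepsilon'$ be the error under $\mu$. If $\varepsilon'>\varepsilon$, then (1) gives
$$I\ge\varepsilon'\log\frac{\varepsilon'}{e\delta}=\varepsilon'\log\frac{\varepsilon'}\varepsilon+\frac{\varepsilon'}\varepsilon I>I,$$
a contradiction. The cost is at most
$$d\Big(\frac I\varepsilon+\log\frac{2e^2}\varepsilon\Big)+\log(e(d+1))+1\le d\Big(\frac I\varepsilon+\log\frac1\varepsilon+8\Big).$$

**(b)** In both cases there is an absolute constant $A\ge1$ with the following property. For every $m$, some learner takes $m$ i.i.d. examples from any distribution, labelled by any row, and outputs a hypothesis of error at most $Ad/m$ with probability at least $1/2$. For partial classes this follows from the expected error $d/(m+1)$ of the one-inclusion predictor [AHHM]. For multiclass problems it is Pabbaraju's theorem [Pab].

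Generate a hypothesis as follows. Choose $m\ge1$ with probability $2^{-m}$, draw $m$ points from $\nu$, give them uniformly random labels, and run the learner. Set
$$\alpha_x=\frac\varepsilon2\cdot\frac{k_x+\log K}{I+\log K},$$
so that $\mathbb E\alpha_x=\varepsilon/2$.

If $\alpha_x\ge1$, every hypothesis has error at most $\alpha_x$. Otherwise let $m=\lceil Ad/\alpha_x\rceil\le2Ad/\alpha_x$. Consider the $m$-tuples whose correct labelling leads to error at most $\alpha_x$ on $x$. They have $\mu_x^m$-measure at least $1/2$. By (1), they have $\nu^m$-measure at least $2^{-2mk_x-2}$.

So we generate a hypothesis of error at most $\alpha_x$ with probability at least $2^{-m(1+2k_x+\log K)-2}$. Moreover,
$$m(1+2k_x+\log K)\le2m(k_x+\log K)\le8Ad(I+\log K)/\varepsilon.$$
Apply Lemma 5 with $\zeta=\varepsilon/2$. ∎

## 5. Proof of Theorem 3

Call a Boolean function $g$ with an input distribution $\pi$ *$(\alpha,b)$-hard* if every deterministic hypothesis has error at most $\alpha$ on a set of $x$ of probability at most $2^{-b}$.

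Given $r\ge1$ and $0<\lambda\le1$, define $(f,\mu)$ as follows. Alice has independent inputs $x_1,\dots,x_r$ for $g$. With probability $\lambda$, Bob has $(i,y)$ with $i$ uniform and $y\sim\pi_{x_i}$, and the answer is $g(x_i,y)$. Otherwise Bob has a dummy symbol, and the answer is $0$. Then $I_\mu=\lambda I_\pi$ and $\mathrm{VC}(f)=r\,\mathrm{VC}(g)$.

**Lemma 8.** If $(g,\pi)$ is $(\alpha,b)$-hard and $b\ge8$, then $D^\mu_{\lambda\alpha/4}(f)\ge rb/4$.

*Proof.* Each message determines one hypothesis per coordinate. By Markov's inequality, for at least half of Alice's inputs the average error of these hypotheses is at most $\alpha/2$. For those inputs, at least $r/2$ coordinates have error at most $\alpha$. For a fixed message, that event has probability at most $2^r2^{-br/2}$. A $C$-bit protocol therefore satisfies $2^{C+r-br/2}\ge1/2$, so $C\ge rb/4$. ∎

**(a)** We use two examples.

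*Augmented index.* Let $g(x,y)=1$ iff the string $y1$ is a prefix of $x\in\{0,1\}^m$. Any two columns are nested or disjoint, so $\mathrm{VC}(g)=1$. Take $x$ and $j\in[m]$ uniform and $y=x_1\cdots x_{j-1}$. Then $I_\pi\le m$.

For a fixed hypothesis, the errors at the $m$ prefixes are independent fair bits. By Hoeffding's inequality, the problem is $(1/4,m/8)$-hard. Take $r=d$, $\lambda=16\varepsilon$ and $m=\lfloor k/(16\varepsilon)\rfloor$. If $m\ge64$, Lemma 8 gives $\Omega(dk/\varepsilon)$.

*Thresholds.* Let $g(x,y)=[y\le x]$ on independent uniform $x,y\in[N]$, where $N=\lfloor1/(12\varepsilon)\rfloor$. Again $\mathrm{VC}(g)=1$. Distinct rows are at distance at least $1/N$, so the problem is $(1/(3N),\log N)$-hard. With $r=d$ and $\lambda=1$, Lemma 8 gives $\Omega(d\log(1/\varepsilon))$.

Take the better of the two examples. If $m<64$, then $k/\varepsilon=O(1)$ and the second suffices.

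**(b)** We use Gavinsky's function [Gav]. Alice has $M\in\mathbb F_2^{m\times m}$ and Bob has $u,v\in\mathbb F_2^m$. The value is $1$ iff $v=(M+M^T)u$ and $u^TMu=0$. Take $M,u$ uniform and $v=(M+M^T)u$, so that $I_\pi\le m$.

Gavinsky gives an $m$-qubit protocol that has no error on this distribution. He also proves that, for every $\pm1$-valued $h$ and every even $s\ge2$,
$$\mathbb E_M\Big|\mathbb E_u\,h\big(u,(M+M^T)u\big)(-1)^{u^TMu}\Big|^s\le2^{2s^2-sm/10}.$$
Markov's inequality with $s=2\lfloor m/100\rfloor$ shows that the problem is $(1/4,\Omega(m^2))$-hard for large $m$.

Take $\lambda=16\varepsilon$, $m=\lfloor k/(16\varepsilon)\rfloor$ and $r=\lfloor q/m\rfloor$. Here $m$ is large because $k\ge1$ and $\varepsilon\le\varepsilon_0$. Sending all $r$ quantum messages costs at most $q$ qubits. Lemma 8 gives the classical bound $\Omega(rm^2)=\Omega(qk/\varepsilon)$. ∎

## 6. Proof of Theorem 4

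We may assume that $t$ is even. Fix a prime $p>t$ and put $L=2^{10}t^8$. Let $V=\mathbb F_{p^n}=\mathbb F_p(\gamma)$, where $n$ is sufficiently large.

Alice has $(x,x')\in V^2$. Bob has $a\in\{0,\dots,L-1\}$ and $w\in V$. Define
$$f=1\iff w=x+\gamma^ax'.$$
This is point–line incidence, with the abscissas restricted to a geometric progression. It is an abelian relative of the shifted equality problem of [AKLN].

### 6.1 The quantum protocol

We combine a random hash with the hidden-matching measurement of [BJK]. The public coins choose a uniform additive character $\chi$ of $V$. With $N=8L$, Alice sends
$$\frac1{\sqrt{2N}}\sum_{u=0}^{N-1}\Big(\overline{\chi(\gamma^ux)}\,|0,u\rangle+\chi(\gamma^ux')\,|1,u\rangle\Big).$$
Bob accepts on the span of the orthonormal vectors
$$\tfrac1{\sqrt2}\big(|0,u\rangle+\chi(\gamma^uw)\,|1,u+a\rangle\big),\qquad0\le u<N-a.$$
His acceptance probability is
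$$\frac1{2N}\sum_{u<N-a}\Big(1+\operatorname{Re}\chi\big(\gamma^u(x+\gamma^ax'-w)\big)\Big).$$
This is at least $7/8$ if $f=1$. If $f=0$, its average over $\chi$ is at most $1/2$. A constant number of independent repetitions gives $Q^{\rm pub}(f)=O(\log t)$, for every $n$.

### 6.2 Reduction to a moment bound

Below, $\|\cdot\|_t$ is the $L^t$ norm with respect to the uniform probability measure.

**Proposition 9.** If $n$ is sufficiently large, then all mean-zero functions $h_0,\dots,h_{L-1}:V\to[-1,1]$ satisfy
$$\Big\|\frac1L\sum_ah_a(x+\gamma^ax')\Big\|_t\le\frac18 .$$

To deduce the theorem, take a $C$-bit protocol with error $1/3$, and take $x,x',a$ uniform. The protocol accepts $w=x+\gamma^ax'$ with probability at least $2/3$. It accepts an independent uniform $w$ with probability at most $1/3+1/|V|$. Fix the coins so that the difference is at least $1/4$.

For a message $M$, let $h_{M,a}$ be the indicator of the accepted values of $w$, minus its mean. Put $F_M=\frac1L\sum_ah_{M,a}(x+\gamma^ax')$. Then
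$$\frac14\le\mathbb E\max_M|F_M|\le\Big(\sum_M\|F_M\|_t^t\Big)^{1/t}\le\frac{2^{C/t}}8 .$$
Hence $C\ge t$.

We prove Proposition 9 first in a triangular model. We then reduce to that model using higher-order Fourier analysis.

### 6.3 The triangular model

**Lemma 10.** Let $A_1,\dots,A_m,B_1,\dots,B_{m'}$ be independent and uniform in $\mathbb F_p$. For $0\le a<L$ and $1\le k\le m$, let
$$W_{a,k}=A_k+B_{j(a,k)}+R_{a,k}\big(A_{<k},B_{<j(a,k)}\big).\tag{4}$$
Here the $R_{a,k}$ are arbitrary $\mathbb F_p$-valued functions, and $j(a,k)$ is strictly increasing in $k$ and injective in $a$. Put $W_a=(W_{a,k})_k$. If the functions $G_a:\mathbb F_p^m\to[-1,1]$ have mean zero, then
$$\Big\|\frac1L\sum_aG_a(W_a)\Big\|_t\le\frac{t^4}{\sqrt L}.$$

*Proof.* We use two classical inequalities, both for $t\ge2$.

- Burkholder [Bur]: changing the signs of martingale differences multiplies the $L^t$ norm of their sum by at most $t-1$.
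- Bonami [Bon]: the $L^t$ norm of a degree-two polynomial in independent random signs is at most $t-1$ times its $L^2$ norm.

Write $G_a=\sum_kG_{a,k}$, where $G_{a,k}$ depends on the first $k$ coordinates and averages to zero over the $k$-th. Put $d_{k,j(a,k)}=G_{a,k}(W_a)$, and $d_{k,j}=0$ at all other positions. Distinct pairs $(a,k)$ occupy distinct positions.

By (4), $d_{k,j}$ depends only on $A_{\le k}$ and $B_{\le j}$. It averages to zero over $A_k$, and also over $B_j$. Indeed, for $j=j(a,k)$, each of these two variables shifts $W_{a,k}$ and leaves $W_{a,1},\dots,W_{a,k-1}$ unchanged.

So the sums $\sum_jd_{k,j}$ are martingale differences for the filtration $(B,A_{\le k})$. For any signs $s_k$, the sums $\sum_ks_kd_{k,j}$ are martingale differences for the filtration $(A,B_{\le j})$. Two applications of Burkholder's inequality give, for all signs $s_k,s'_j$,
$$\Big\|\sum d_{k,j}\Big\|_t\le t^2\Big\|\sum s_ks'_jd_{k,j}\Big\|_t .$$
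Average the $t$-th power over random signs and apply Bonami's inequality. With $S_a^2=\sum_kG_{a,k}(W_a)^2$, this gives
$$\Big\|\sum_aG_a(W_a)\Big\|_t\le t^3\Big\|\Big(\sum_aS_a^2\Big)^{1/2}\Big\|_t\le t^3\Big(\sum_a\|S_a\|_t^2\Big)^{1/2}.$$

Finally, $S_a^t\le\mathbb E_s|\sum_ks_kG_{a,k}(W_a)|^t$ pointwise. One more application of Burkholder's inequality gives $\|S_a\|_t\le t$. ∎

### 6.4 Proof of Proposition 9

View $V$ as $\mathbb F_p^n$. All polynomials are over $\mathbb F_p$, and $e(P)=\exp(2\pi iP/p)$. We use two published theorems. Their constants do not depend on the number of variables.

- **Inverse theorem** [BTZ, TZ]. Let $p>t$. If $|u|\le2$ and the Gowers norm satisfies $\|u\|_{U^t}\ge\xi$, then $|\mathbb E\,u\,e(P)|\ge c(p,t,\xi)>0$ for some $P$ of degree less than $t$.
- **Bias implies low rank** [GT]. If $P$ has degree $d<p$ and $|\mathbb E\,e(P)|\ge\xi$, then $P$ is a function of $O_{p,d,\xi}(1)$ polynomials of degree less than $d$.

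Suppose that the proposition fails for infinitely many $n$. Choose a counterexample for each such $n$, and fix a nonprincipal ultrafilter on these values of $n$. Limits, and the phrase "most $n$", refer to this ultrafilter.

**Step 1: remove the uniform part.** Let $\xi=(t/(2\sqrt L))^t$. We can write $h_a=g_a+u_a$, where $\|u_a\|_{U^t}\le\xi$ and $g_a$ is the conditional expectation of $h_a$ given boundedly many polynomials of degree less than $t$.

This is the usual energy increment. While $\|u_a\|_{U^t}>\xi$, adjoin the polynomial supplied by the inverse theorem. This raises $\|g_a\|_2^2\le1$ by at least $c(p,t,\xi)^2$. Note that $g_a$ has mean zero, $|g_a|\le1$ and $|u_a|\le2$.

Expand the $t$-th moment of $\frac1L\sum_au_a(x+\gamma^ax')$ as an average over tuples $(a_1,\dots,a_t)$. For $n>L$ the elements $\gamma^a$ are distinct. So each form $x+\gamma^ax'$ maps the kernel of any other such form bijectively onto $V$.

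Suppose that some index $a$ occurs exactly once in the tuple. Apply Cauchy–Schwarz once along the kernel of each other form that occurs (the generalized von Neumann inequality). This bounds the term by $2^{t-1}\|u_a\|_{U^t}\le2^{t-1}\xi$.

The remaining tuples have at most $t/2$ distinct entries. They form a fraction at most $L^{t/2}(t/2)^t/L^t=\xi$ of all tuples, and each contributes at most $2^t$. Hence
$$\Big\|\frac1L\sum_au_a(x+\gamma^ax')\Big\|_t\le\frac{2t}{\sqrt L}.\tag{5}$$

**Step 2: regularize.** From now on, a *polynomial* is a sequence of polynomials indexed by $n$. Two sequences are identified if they agree for most $n$.

Call a homogeneous polynomial of degree $d\ge1$ *negligible* if, for most $n$, it is a function of a bounded number of polynomials of degree less than $d$. The negligible polynomials of degree $d$ form a vector space, which is zero when $d=1$.

There are homogeneous $P_1,\dots,P_m$, of degrees between $1$ and $t-1$, with two properties:

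- $g_a=G^{(n)}_a(P_1,\dots,P_m)$ for some functions $G_a^{(n)}:\mathbb F_p^m\to[-1,1]$.
- The $P_k$ of each degree are linearly independent modulo negligible polynomials.

To obtain them, start with the nonconstant homogeneous parts of the polynomials from Step 1. Whenever a nontrivial combination of degree $d$ is negligible, delete one of its members. Adjoin the nonconstant homogeneous parts of the lower-degree polynomials that determine the combination. The vector of counts, read from the top degree down, decreases lexicographically, so the procedure terminates. List the $P_k$ in order of increasing degree.

**Step 3: polynomials on $V^2$.** For $1\le i+j<t$, let $\mathcal M_{i,j}$ be the space of polynomials of bidegree $(i,j)$ in $(x,x')$, modulo those that are negligible on $V^2$. We need three facts.

*(i) A finite family of bihomogeneous polynomials that is linearly independent within each $\mathcal M_{i,j}$ is jointly uniform in the limit.*

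If a homogeneous $Q$ is negligible, then so is $Q(x,\lambda x')$ for each $\lambda\in\mathbb F_p$. Since $\deg Q<p$, interpolation in $\lambda$ shows that every bihomogeneous part of $Q$ is negligible. So in any nontrivial combination of the family, the part of top degree is not negligible. By [GT], the bias of the combination tends to zero. Fourier inversion gives (i).

*(ii) $\mathcal M_{d-1,1}$ is a torsion-free $\mathbb F_p[T]$-module, where $(TQ)(x,x')=Q(x,\gamma x')$.*

Since $Q$ is linear in $x'$, we have $\varphi(T)Q=Q(x,\varphi(\gamma)x')$ for every $\varphi\in\mathbb F_p[T]$. If $\varphi\ne0$, then $\varphi(\gamma)\ne0$ once $n>\deg\varphi$. An invertible linear substitution preserves negligibility in both directions.

*(iii) For $P$ homogeneous of degree $d$ on $V$, let $\partial P$ be the part of $P(x+x')$ of bidegree $(d-1,1)$. For the $P_k$ of degree $d$, the $\partial P_k$ are independent in $\mathcal M_{d-1,1}$, and the $P_k(x)$ are independent in $\mathcal M_{d,0}$.*

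This follows by restricting to $x'=x$. Euler's identity gives $\partial P(x,x)=d\,P(x)$, and $d\neq0$ in $\mathbb F_p$.

**Step 4: choose coordinates.** Let $\mathcal L_d$ initially consist of the bihomogeneous parts of $P_k(x+\gamma^ax')$, over all $a$ and all $P_k$ of degree $d$. The part of bidegree $(d,0)$ is $P_k(x)$. The part of bidegree $(d-1,1)$ is $T^a\partial P_k$. For $d=t-1,\dots,1$ in turn, do the following.

1. The members of $\mathcal L_d$ in $\mathcal M_{d-1,1}$ generate a finitely generated torsion-free $\mathbb F_p[T]$-module. This module is free, say with basis $b_1,\dots,b_\rho$. Take the polynomials $T^ub_v$ with $0\le u\le U$ as *$B$-coordinates*, where $U$ is large enough that they span those members over $\mathbb F_p$. Order them lexicographically by $(u,v)$.

2. By (iii) and Gaussian elimination, make an invertible linear change of the $P_k$ of degree $d$ so that the $\partial P_k$ have strictly increasing leading terms $T^{u_k}b_{v_k}$, each with coefficient $1$. This reparametrizes the $G_a^{(n)}$ and preserves the span of $\mathcal L_d$. The leading term of $T^a\partial P_k$ is now $T^{u_k+a}b_{v_k}$.

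3. Take $A_k=P_k(x)$ as the *$A$-coordinates*. Extend them to a basis of the span of $\mathcal L_d$ in $\mathcal M_{d,0}$. Choose a basis of its span in each remaining bidegree. Call all these additional polynomials *$C$-coordinates*.

4. Each member of $\mathcal L_d$ is now a linear combination of coordinates of its own bidegree, plus a function of finitely many polynomials of lower degree. Add the nonconstant bihomogeneous parts of those polynomials to the lower lists.

By induction upwards on $d$, each member of $\mathcal L_d$ equals its linear combination plus a function of the coordinates of degree less than $d$. Order all the $B$-coordinates first by degree and then as in item 1. We obtain
$$P_k(x+\gamma^ax')=A_k+B_{j(a,k)}+R_{a,k}\big(A_{<k},B_{<j(a,k)},C\big),$$
where $B_{j(a,k)}$ is the leading term from item 2. The index $j(a,k)$ is strictly increasing in $k$ and injective in $a$.

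**Step 5: pass to the limit.** The $R_{a,k}$ are maps between fixed finite sets, so they are the same for most $n$. The functions $G_a^{(n)}$ converge to functions $G_a:\mathbb F_p^m\to[-1,1]$. By (i), the joint law of $(A,B,C)$ converges to the uniform law.

For each value of $C$, the limit is the model (4). Each $W_a$ is uniform in that model, so $\mathbb E\,G_a=\lim\mathbb E\,g_a=0$. Apply Lemma 10 for each value of $C$ and add (5):
$$\lim\Big\|\frac1L\sum_ah_a(x+\gamma^ax')\Big\|_t\le\frac{t^4+2t}{\sqrt L}\le\frac1{16}.$$
Every counterexample has norm greater than $1/8$, so this is a contradiction. Proposition 9 and Theorem 4 follow. ∎

## 7. Limits of the results

Theorem 1 does not extend to relations, because Hidden Matching has an exponential gap under a product distribution [BJK].

Theorem 3(b) shows that Theorem 1 is tight for exact quantum protocols with $q\ge I/\eta$ and $I\ge1$. We do not know whether the dependence on $I$ must be linear when $q\ll I$. We also do not know whether the factor $\eta^{-2}$ is needed at constant $\varepsilon$.

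It remains open whether Theorem 4 holds with inputs of length polynomial in $t$. By Newman's theorem, that would remove the need for shared randomness.
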